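\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{ex}[lemma]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pe}{\mathbb{P}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Ah}{\mathcal{A}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Jh}{\mathcal{J}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Vh}{\mathcal{V}}
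\newcommand{\NM}{\mathsf{NM}}
\newcommand{\tensor}{\otimes}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Spec}{Spec}

\title{Tensor functors on Nori motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Tannaka duality for Nori motives over a base. An exact tensor functor between the categories attached to two normal projective complex varieties, linear over the motives of $\C$, receives a unique tensor transformation from the pull-back along a unique morphism. The same method proves the birational section conjecture for motivic Galois groups over $\C$, in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
In his letter to Faltings of 1983, Grothendieck \cite{Gr} proposed to recover the points of a curve from the sections of its arithmetic fundamental group. This is an instance of a Tannakian principle: the points of a space should be the tensor functors on its category of sheaves. For quasi-coherent sheaves the principle is a theorem, see \cite{Lu} and \cite{BC}.

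The same question can be asked for motives. Nori's category $\NM_k$ is a tensor category, see \cite{HMS}. Barbieri-Viale, Huber and Prest \cite{BHP} rebuilt its tensor product from a universal property, with motives over a base as one intended application. By work of Ivorra--Morel \cite{IM}, Terenzi \cite{Te} and Tubach \cite{Tu}, every variety $X$ now has an abelian tensor category $\Mh(X)$ of Nori motivic sheaves. Universal properties produce tensor functors on these categories, but they do not classify them.

In this paper we show that all such functors are governed by geometry. Let $k$ be algebraically closed and of infinite transcendence degree over $\Q$, e.g.\ $k=\C$. Let $X$ be a projective variety and $L$ an extension of $k$. Our main result, Theorem~\ref{thm:centre}, says that for every exact tensor functor $F:\Mh(X)\to\NM_L$ over $\NM_k$ there is a unique point $x\in X(L)$ with a unique tensor transformation $x^*\to F$ over $\NM_k$. This transformation need not be invertible, as the example of limit motives shows. In Theorem~\ref{thm:morphism} we globalise the statement. For normal $Y$, the connected components of the category of tensor functors $\Mh(X)\to\Mh(Y)$ over $\NM_k$ are indexed by the morphisms $f:Y\to X$, and $f^*$ is initial in its component.

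We then apply this to the motivic Galois group $G(K)$ of a function field $K/k$. Every section of $G(K)\to G(k)$ is centred at a unique valuation and is a twisted limit motive functor there, see Theorem~\ref{thm:section}. This is the motivic form of the birational section conjecture, in any dimension. For curves we obtain a complete list of the sections in Corollary~\ref{cor:curves}. As $k$ is algebraically closed, its ordinary Galois group plays no role.

The proof has two ingredients.
\begin{enumerate}
\item The Steinberg relation determines the effect of $F$ on Kummer motives. This locates the point $x$, see Section~\ref{sec:line}.
\item We remove a general point $y$ from a line through $x$. The functor $F$ evaluates cohomology classes on the punctured line, and the residue of this evaluation at $y=x$ is the desired map $x^*\Fh\to F(\Fh)$, see Sections~\ref{sec:residues} and~\ref{sec:centres}.
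\end{enumerate}
It is the second step which passes from Kummer motives to all motives.

The closest earlier results concern profinite Galois groups. Koenigsmann \cite{Ko} proved the birational section conjecture for curves over $p$-adic fields. Bresciani \cite{Br} proved it over finitely generated fields for sections which remain birationally liftable after adjoining a variable, see also Pop \cite{Po}. Our general point $y$ plays the role of his variable. The idea of finding field embeddings and valuations from the Steinberg relation is due to Bogomolov, Rovinsky and Tschinkel, see \cite{BT}, \cite{BRT}. Wang \cite{Wa} proves a Hodge theoretic analogue of Mochizuki's theorem on morphisms of hyperbolic curves. On the motivic side, the reconstruction of the Zariski space of $X$ is treated in \cite{Te}.

We prove nothing about number fields, and some hypothesis on $k$ appears to be necessary. Our statements are false for mixed Hodge structures, and over $\Qb$ they would contradict Beilinson's conjecture on the vanishing of $\Ext^2$, see Remark~\ref{rem:sharp}.

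\subsection*{Notation}
All fields have characteristic zero. Except in Remark~\ref{rem:sharp}, the field $k$ is algebraically closed and of infinite transcendence degree over $\Q$. A variety is a reduced quasi-projective scheme over a field, which is $k$ unless we say otherwise. Motives have rational coefficients. Tensor categories and tensor functors are symmetric, unital and $\Q$-linear. We write $Rf_*$ for the derived direct image and $f_*$ for its $H^0$.

\section{Motives over a base}\label{sec:base}

We use the following results. The equivalence with the derived category of the constructible heart and the continuity property are due to Tubach.

\begin{thm}[{\cite{IM}, \cite{Te}, \cite{Tu}}]\label{thm:input}
To every variety $X$ over a field there is attached an abelian tensor category $\Mh(X)$, with the following properties.
\begin{enumerate}
\item $\Mh(\Spec L)$ is Nori's Tannakian category $\NM_L$. Its morphisms satisfy Galois descent.
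\item The categories $D(X)=D^b(\Mh(X))$ carry the six operations. The functors $f^*$ and $\Fh\tensor-$, for $\Fh\in\Mh(X)$, are exact and are computed termwise.
\item The $\ell$-adic realisation, and the Betti realisation over subfields of $\C$, are conservative, exact for the standard $t$-structure and compatible with the operations. There is also a functor from Voevodsky's motives over $X$ to $D(X)$ which is compatible with the operations.
\item Pull-back is defined for extensions of the ground field as well. If $X=\varprojlim X_i$ with affine transition maps, then $D(X)=\varinjlim D(X_i)$.
\end{enumerate}
\end{thm}

We call the objects of $\Mh(X)$ sheaves and refer to (4) as continuity. Exactness and equality of morphisms in $\Mh(X)$ can be tested on a realisation, hence on the stalks at closed points. A sheaf is \emph{lisse} if its realisation is a local system, or equivalently if it is dualisable. The pull-backs $M_X$ of motives $M$ over the ground field are called \emph{constant}.

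\begin{defn}
Let $Y$ be a variety or the spectrum of an extension $L$ of $k$.
\begin{enumerate}
\item A \emph{tensor functor over $k$} is an exact tensor functor $F:\Mh(X)\to\Mh(Y)$ together with a tensor isomorphism $F(M_X)\cong M_Y$, natural in $M\in\NM_k$. A \emph{morphism} of such functors is a tensor transformation which is the identity on constant sheaves.
\item For $Y=\Spec L$ we call $F$ a \emph{tensor point} of $X$ with values in $L$.
\item A \emph{centre} of a tensor point $F$ is a point $x\in X(L)$ together with a morphism $\xi:x^*\to F$.
\end{enumerate}
\end{defn}

Exact functors and natural transformations between them are always extended termwise to the derived categories.

Let $F$ be a tensor point, let $i:V\to X$ be locally closed and put $\Q_V=i_!\Q$. This is a subquotient of the unit. As the unit of $\NM_L$ is simple, $F(\Q_V)$ is $0$ or $\unit$. In the second case we say that $F$ \emph{lives on} $V$.

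\begin{lemma}\label{lem:support}
Let $F$ be a tensor point of $X$.
\begin{enumerate}
\item If $F$ lives on $V$, then $F_V=F\circ i_!$ is a tensor point of $V$ and $F\cong F_V\circ i^*$.
\item There is a smallest closed subset $Z$ on which $F$ lives. It is irreducible and $F$ lives on every dense open subset of $Z$.
\item If $(x,\xi)$ is a centre, then $F$ lives on every open neighbourhood of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from $i_!i^*\Fh=\Fh\tensor\Q_V$. As $\Q_{V\cap V'}=\Q_V\tensor\Q_{V'}$, the functor lives on $V\cap V'$ if and only if it lives on both $V$ and $V'$. If it lives on $V$ and $V'\subset V$ is closed, then by exactness it lives on precisely one of $V'$ and $V\setminus V'$. This gives (2). In (3), the isomorphism $x^*\Q_V\to x^*\Q=F(\Q)$ factors through $F(\Q_V)$.
\end{proof}

\subsection*{Kummer classes}
Put $H^i(U,n)=\Hom_{D(U)}(\Q,\Q(n)[i])$. Motivic cohomology provides a homomorphism $\kappa:\Oh(U)^*\to H^1(U,1)$, and the Steinberg relation $\kappa(f)\kappa(1-f)=0$ holds in $H^2(U,2)$. The Betti realisation of $\kappa(f)$ is the class of $df/f$. A tensor point living on $U$ induces maps $H^i(U,n)\to H^i(L,n)$ which respect products. For $e,e'\in H^1(L,1)$ we write $e\equiv e'$ if $e-e'$ comes from $H^1(\Qb,1)$.

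\begin{lemma}\label{lem:kummer}
Let $L$ be algebraically closed.
\begin{enumerate}
\item For every $e\in H^1(L,1)$ there is $u\in L^*$ with $e\equiv\kappa(u)$. It is unique up to $\Qb^*$.
\item If $e\equiv\kappa(u)$, $e'\equiv\kappa(u')$ and $ee'=0$, then $u$ and $u'$ are algebraically dependent over $\Qb$.
\end{enumerate}
\end{lemma}
\begin{proof}
By continuity we may work on a smooth connected affine $\Qb$-variety $U$ with $\Oh(U)\subset L$. The Leray spectral sequence gives an exact sequence
\[ 0\to H^1(\Qb,1)\to H^1(U,1)\to\Hom_{\NM_{\Qb}}(\unit,H^1(U)(1)).\]
The image of $e$ on the right is a Hodge class. Hence a multiple of it is represented by a logarithmic form $\omega$ with periods in $2\pi i\Z$. The function $\exp\int\omega$ has moderate growth, so it is a unit on $U_\C$, and up to a constant it is defined over $\Qb$. A root of this unit is the required $u$.

Logarithmic forms inject into cohomology by \cite[3.2.13, 3.2.14]{HodgeII}, and classes coming from $\Qb$ have trivial Betti realisation. Thus $\kappa(u)\equiv0$ implies $du=0$, and $ee'=0$ implies $du\wedge du'=0$.
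\end{proof}

\section{The projective line}\label{sec:line}

In this section $L\supset k$ is algebraically closed. We begin with a statement on fields.

\begin{lemma}\label{lem:fields}
Let $A\subset k$ be cofinite and let $u_a\in L^*$ for $a\in A$. Assume that $u_a/(a-b)$ and $u_b/(a-b)$ are algebraically dependent over $\Qb$ whenever $a\neq b$. Then there is $\tau\in\Pe^1(L)$ such that
\begin{equation}\label{eq:fit}
 \frac{u_a}{u_b}\in\frac{\tau-a}{\tau-b}\cdot\Qb^*
\end{equation}
for all $a,b\in A\setminus\{\tau\}$. For $\tau=\infty$ the fraction is read as $1$.
\end{lemma}
\begin{proof}
We first find $\tau$ such that \eqref{eq:fit} holds for $a,b\neq\tau$ in a given finite set $B\subset A$. Let $L_0\subset L$ be the algebraic closure of the field generated by the $a$ and $u_a$ for $a\in B$. Choose $y\in A\setminus L_0$. For $a\in B$ the element $z_a=(y-a)/u_a$ generates $L_0(y)$ over $L_0$. By assumption $u_y/(y-a)$ is algebraic over $\Qb(z_a)$, hence so is $u_y/u_a$. The minimal polynomial of $u_y/u_a$ stays irreducible over the regular extension $L_0(z_a)$ of $\Qb(z_a)$. Therefore the minimal polynomial $\sum_j c_j(y)T^{n-j}$ of $u_y$ over $L_0(y)$ satisfies
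\[ c_j(y)=u_a^j\,c_{a,j}\Big(\frac{y-a}{u_a}\Big)\qquad\text{with } c_{a,j}\in\Qb(z),\]
for every $a\in B$. If all $c_j$ are constant, then $n=1$ and $u_y/u_a\in\Qb$ for all $a\in B$. In this case we take $\tau=\infty$. Otherwise some non-constant $c_j$ has a zero or pole $\tau\in L_0$. Then $(\tau-a)/u_a$ is a zero or pole of $c_{a,j}$, so it lies in $\Qb$ for all $a\in B$. This gives \eqref{eq:fit}.

Now assume that $B$ contains six algebraically independent elements. Suppose that $\tau\neq\tau'$ both work for $B$. Then a M\"obius transformation which sends $\tau,\tau'$ and one further point of $B$ to $0,\infty,1$ maps $B\setminus\{\tau,\tau'\}$ into $\Qb$. So four algebraically independent elements have an algebraic cross ratio, which is absurd. Hence $\tau$ is unique for all large $B$, and it works for $A$.
\end{proof}

\begin{prop}\label{prop:line}
Let $F$ be a tensor point of $\Pe^1$ with values in $L$. There are $\tau\in\Pe^1(L)$ and a finite set $\Sigma\subset\Pe^1(k)$ with the following properties.
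\begin{enumerate}
\item A point of $\Pe^1(k)\setminus\Sigma$ is different from $\tau$, and $F$ does not live on it.
\item If the divisor of $f\in k(t)^*$ avoids $\Sigma$, then $F\kappa(f)\equiv\kappa(f(\tau))$.
\end{enumerate}
\end{prop}
\begin{proof}
The functor lives on at most one closed point. We choose the coordinate so that this is not $\infty$, and let $A\subset k$ be the set of points on which $F$ does not live. For $a\in A$ write $F\kappa(t-a)\equiv\kappa(u_a)$ by Lemma~\ref{lem:kummer}. For $c\in k^*$ we have $F\kappa(c)=\kappa(c)$. We apply $F$ to the Steinberg relation for
\[ \frac{t-a}{b-a}+\frac{t-b}{a-b}=1.\]
By Lemma~\ref{lem:kummer}~(2) the $u_a$ satisfy the assumption of Lemma~\ref{lem:fields}. This gives $\tau$. Let $\Sigma$ be the complement of $A\setminus\{\tau\}$ in $\Pe^1(k)$. A function as in (2) is a product of a constant and of functions $(t-a)/(t-b)$ with $a,b\in A\setminus\{\tau\}$. So (2) follows from \eqref{eq:fit}.
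\end{proof}

\section{Residues}\label{sec:residues}

We now explain how to produce morphisms out of a stalk. Let $L_0\subset L$ be algebraically closed fields, $\tau\in L_0$ and $y\in L\setminus L_0$. Let $\Gh$ be a sheaf on $\Pe^1_{L_0}$ which is lisse near $\infty$. Its base change to $L$ is lisse near $y$. We put
\[ C(\Gh)=R\Gamma(\A^1_{L_0},\Gh)\in D(L_0),\qquad C_y(\Gh)=R\Gamma(\A^1_L\setminus\{y\},\Gh)\in D(L).\]

\begin{defn}
An \emph{evaluation} is a triple $(\Gh,N,\phi)$ with $\Gh$ as above, $N\in\NM_{L_0}$ and $\phi:C_y(\Gh)\to N_L$ a morphism in $D(L)$, such that the composition $C(\Gh)_L\to C_y(\Gh)\to N_L$ comes from $D(L_0)$. A morphism $(\Gh,N,\phi)\to(\Gh',N',\phi')$ is a pair of morphisms $a:\Gh\to\Gh'$ and $b:N\to N'$ over $L_0$ with $b\circ\phi=\phi'\circ C_y(a)$.
\end{defn}

\begin{ex}\label{ex:eval}
\begin{enumerate}
\item Restriction to the point $\tau$ is an evaluation $(\Gh,\Gh_\tau,r)$.
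\item Let $\Gh$ be constant with value $M$. The class $\kappa(t-y)$ defines a morphism $M_L(-1)[-1]\to C_y(\Gh)$. We say that an evaluation $(\Gh,M,\phi)$ is of \emph{Kummer type} if the composition of $\phi$ with this morphism is $\id_M\tensor e$ for some $e\equiv\kappa(\tau-y)$. For constant $\Gh$, the evaluation in (1) is of Kummer type.
\end{enumerate}
\end{ex}

\begin{prop}\label{prop:residue}
Let a finite diagram of evaluations be given. Then one can attach to each of its objects $(\Gh,N,\phi)$ a morphism $\res(\phi):\Gh_\tau\to N$ such that
\begin{enumerate}
\item $b\circ\res(\phi)=\res(\phi')\circ a_\tau$ for each arrow $(a,b)$ of the diagram;
\item $\res(\phi)=\id$ for the evaluations of Kummer type;
\item $\res(r)=\id$ for the evaluations given by restriction to $\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
We let the puncture move. Let $T=\Spec L_0[y]$. Let $w:W\to\Pe^1\times T$ be the complement of the two sections $t=\infty$ and $t=y$. Put
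\[ \Hh(\Gh)=R\mathrm{pr}_{2*}(\mathrm{pr}_1^*\Gh\tensor Rw_*\Q)\in D(T).\]
By proper base change, and because $\Gh_L$ is lisse at $\infty$ and $y$, its pull-back along $\Spec L\to T$ is $C_y(\Gh)$. We normalise Gysin maps so that the residue of $\kappa(f)$ along a divisor is the order of $f$. The Gysin triangle of the section $t=y$ gives a triangle
\begin{equation}\label{eq:triangle}
 C(\Gh)_T\to\Hh(\Gh)\to\Gh|_T(-1)[-1]\xrightarrow{+1}
\end{equation}
which is functorial in $\Gh$. By Artin vanishing $H^2C(\Gh)=0$. Taking the stalk at $y=\tau$ we get an exact sequence
\begin{equation}\label{eq:stalk}
 H^1C(\Gh)\to H^1(\Hh(\Gh))_\tau\to\Gh_\tau(-1)\to0.
\end{equation}
This holds whether or not $\Gh$ is lisse at $\tau$.

By continuity there is a smooth connected affine $L_0$-variety $U$, with $L_0[y]\subset\Oh(U)\subset L$, over which each $\phi$ extends to a morphism
\[ \phi_U:g^*\Hh(\Gh)\to N_U.\]
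Here $g:U\to T$ is the structural map. We may assume that the finitely many identities involved also hold over $U$, namely those which define evaluations, their morphisms and the Kummer type.

Choose a normal compactification of $U$ on which $g$ extends to a map to $\Pe^1$. This map is surjective, and we choose a component of its fibre over $\tau$. After shrinking, we obtain a smooth variety $S$ with a map $g:S\to T$ and a smooth connected divisor $E\subset S$, such that $j:U\to S$ is the complement of $E$ and $y-\tau$ has order $m>0$ along $E$. Fix $s\in E(L_0)$.

By adjunction $\phi_U$ gives $g^*\Hh(\Gh)\to Rj_*N_U$ on $S$. We apply $H^1$ and take the stalk at $s$:
\begin{equation}\label{eq:res}
 H^1(\Hh(\Gh))_\tau\to(R^1j_*N_U)_s=N(-1).
\end{equation}
By the definition of an evaluation, the composition $C(\Gh)_S\to Rj_*N_U$ factors through $N_S$, which has no $H^1$. Hence \eqref{eq:res} vanishes on $H^1C(\Gh)$. By \eqref{eq:stalk} it induces a morphism $\Gh_\tau\to N$. We define $\res(\phi)$ as $1/m$ times this morphism.

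The same $(S,E,s)$ is used for the whole diagram, so (1) holds. For constant $\Gh$, the class $\kappa(t-y)$ on $W$ defines a section of the second map in \eqref{eq:triangle}. If $\phi$ is of Kummer type, then $m\cdot\res(\phi)$ is therefore multiplication by the residue of $e$ along $E$. This is the order of $\tau-y$, which is $m$. This proves (2).

For (3) put $M=\Gh_\tau$. We may enlarge the diagram at the outset by the restrictions to $\tau$ of the sheaves in $\Gh\to\tau_*M\leftarrow M_{\Pe^1}$, together with these two arrows. Both are the identity on the stalk at $\tau$. Hence (3) follows from (1) and (2).
\end{proof}

\begin{cor}\label{cor:vanish}
Let $\delta:\Gh_\tau\to N$ be a morphism in $\NM_{L_0}$ such that $\delta\circ r:C_y(\Gh)\to N_L$ is zero. Then $\delta=0$.
\end{cor}
\begin{proof}
Both $(\id,\delta)$ and $(\id,0)$ are morphisms $(\Gh,\Gh_\tau,r)\to(\Gh,N,0)$. Hence $\delta=\res(0)=0$.
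\end{proof}

\begin{rem}
The cohomology of a line with one moving point is also the main tool of Nori's \cite{No}, where it serves to embed a sheaf into one without cohomology. Here it is used through its degeneration at $y=\tau$.
\end{rem}

\section{Centres}\label{sec:centres}

\subsection*{Products of lines}
Let $L\supset k$ be algebraically closed and $P=(\Pe^1)^n$. For $n\geq1$ write $P=P'\times\Pe^1$ with projections $\pi$ and $t$. For a finite set $Z\subset\Pe^1(k)$ let $\Jh_Z\in D(\Pe^1)$ be the derived direct image of the unit of $\Pe^1\setminus Z$. For $\Fh\in\Mh(P)$ put
\[ R_Z(\Fh)=R\pi_*(\Fh\tensor t^*\Jh_Z)\in D(P').\]
There are morphisms
\begin{equation}\label{eq:zigzag}
 \pi^*R_Z(\Fh)\longrightarrow\Fh\tensor t^*\Jh_Z\longleftarrow\Fh
\end{equation}
which are natural in $\Fh$ and compatible with enlarging $Z$. A tensor point $F$ which does not live on $t^{-1}(Z)$ inverts the second arrow. We get
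\[ \epsilon^F_Z:F(\pi^*R_Z(\Fh))\to F(\Fh).\]
Note that $F$ lives on at most one closed fibre of $t$.

Let $x=(x',\tau)\in P(L)$ and let $\Gh$ be the restriction of $\Fh$ to the line $x'\times\Pe^1=\Pe^1_L$. If $\Gh$ is lisse along $Z$, then proper base change gives
\begin{equation}\label{eq:fibre}
 x'^*R_Z(\Fh)=R\Gamma(\Pe^1_L\setminus Z,\Gh).
\end{equation}
If in addition $\tau\notin Z$, then $\epsilon_Z^{x^*}$ is the restriction to $\tau$.

\begin{prop}[Rigidity]\label{prop:rigid}
Let $F$ be a tensor point of $P$, let $x\in P(L)$ and $Q\in\NM_L$. A natural transformation $\delta:x^*\to F\tensor Q$ which vanishes on constant sheaves is zero.
\end{prop}
\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. So $\delta$ vanishes on sheaves pulled back from $P'$, and hence on complexes pulled back from $P'$.

Fix $\Fh\in\Mh(P)$. Choose the last coordinate so that $\tau\neq\infty$, that $\Gh$ is lisse at $\infty$ and that $F$ does not live on $t^{-1}(\infty)$. By continuity, $\tau$, $\Gh$, $N=F(\Fh)\tensor Q$ and $\delta_\Fh$ are defined over an algebraically closed subfield $L_0\subset L$ of finite transcendence degree. Choose $y\in k\setminus L_0$ such that $F$ does not live on $t^{-1}(y)$, and put $Z=\{\infty,y\}$. Naturality of $\delta$ with respect to \eqref{eq:zigzag} gives
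\[ \delta_\Fh\circ r=(\epsilon^F_Z\tensor\id_Q)\circ\delta_{\pi^*R_Z(\Fh)}=0.\]
By Corollary~\ref{cor:vanish} we have $\delta_\Fh=0$.
\end{proof}

\begin{prop}\label{prop:exist}
Every tensor point $F$ of $P$ with values in $L$ has a centre.
\end{prop}
\begin{proof}
Again we argue by induction, with nothing to prove for $n=0$. Let $(x',\xi')$ be a centre of $F\circ\pi^*$. Let $\tau$ and $\Sigma$ be attached to $F\circ t^*$ by Proposition~\ref{prop:line}. Put $x=(x',\tau)$.

We first construct $\xi$ on a finite diagram $\Delta$ of objects and morphisms of $\Mh(P)$. Choose the last coordinate so that $\infty\notin\Sigma$ and so that for every $\Fh$ in $\Delta$ the restriction $\Gh$ is lisse at $\infty$. For $Z$ disjoint from $\Sigma$ consider
\[ \phi_Z(\Fh):x'^*R_Z(\Fh)\xrightarrow{\xi'}F(\pi^*R_Z(\Fh))\xrightarrow{\epsilon^F_Z}F(\Fh).\]
Choose an algebraically closed subfield $L_0\subset L$ of finite transcendence degree over which the following are defined: the point $\tau$, the sheaves $\Gh$, the motives $F(\Fh)$, the morphisms between them induced by $\Delta$, and the morphisms $\phi_{\{\infty\}}(\Fh)$. After this, choose $y\in k$ outside $L_0$ and $\Sigma$, and put $Z=\{\infty,y\}$.

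By \eqref{eq:fibre}, $\phi_Z(\Fh)$ is a morphism $C_y(\Gh)\to F(\Fh)$. Its composition with $C(\Gh)_L\to C_y(\Gh)$ is $\phi_{\{\infty\}}(\Fh)$, which is defined over $L_0$. Hence it is an evaluation, and the arrows of $\Delta$ give morphisms of evaluations.

Let $\Fh=M_P$ be constant. The morphism
\[ \id_M\tensor\kappa(t-y):M_P(-1)[-1]\to\Fh\tensor t^*\Jh_Z\]
is adjoint to a morphism $c:M_{P'}(-1)[-1]\to R_Z(\Fh)$, and $x'^*c$ is the morphism of Example~\ref{ex:eval}~(2). As $\xi'$ is natural and is the identity on constant sheaves,
\[ \phi_Z(\Fh)\circ x'^*c=\id_M\tensor F\kappa(t-y).\]
The divisor of $t-y$ avoids $\Sigma$, so $F\kappa(t-y)\equiv\kappa(\tau-y)$. Thus $\phi_Z(\Fh)$ is of Kummer type. Proposition~\ref{prop:residue} now gives morphisms
\[ \res(\phi_Z(\Fh)):x^*\Fh=\Gh_\tau\to F(\Fh)\]
which commute with the arrows of $\Delta$ and are the identity on its constant objects.

The families of morphisms with these two properties form an affine subspace of the finite-dimensional $\Q$-vector space $\prod_{\Fh\in\Delta}\Hom(x^*\Fh,F(\Fh))$. We have shown that it is not empty. A filtered inverse limit of non-empty finite-dimensional affine spaces along affine maps is not empty, see \cite[III, \S7.4]{Bo}. Hence there is a natural transformation $\xi:x^*\to F$ on all of $\Mh(P)$ which is the identity on constant sheaves.

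It remains to see that $\xi$ is a tensor transformation. For fixed $\Fh'$, the difference $\xi_{\Fh\tensor\Fh'}-\xi_\Fh\tensor\xi_{\Fh'}$ can be viewed as a natural transformation $x^*\to F\tensor Q$ in $\Fh$, where $Q=F(\Fh')\tensor(x^*\Fh')^\vee$. If $\Fh'$ is constant, it vanishes for constant $\Fh$, hence for all $\Fh$ by Proposition~\ref{prop:rigid}. By symmetry, the difference vanishes for constant $\Fh$ and arbitrary $\Fh'$. A second application of Proposition~\ref{prop:rigid} shows that it always vanishes.
\end{proof}

\subsection*{Projective varieties}

\begin{thm}\label{thm:centre}
Let $X$ be a projective variety and $L$ any extension of $k$. Every tensor point $F:\Mh(X)\to\NM_L$ has a unique centre $(x,\xi)$.
\end{thm}
\begin{proof}
We may assume that $L$ is algebraically closed. Indeed, the centre over $\bar L$ is then Galois invariant by uniqueness, so it descends to $L$.

We start with existence. Let $Z\subset X$ be as in Lemma~\ref{lem:support}~(2). Embed it into a projective space with coordinates $T_i$, none of which vanishes on all of $Z$. Let $V\subset Z$ be the open set where all $T_i$ are non-zero. The functions $T_i/T_j$ define a locally closed immersion of $V$ into a product of lines $P$. Let $i:Z'\to P$ be the closure. At each point of $Z'$ there is an index $j$ such that all $T_i/T_j$ are regular: take a valuation of $k(Z)$ centred at the point and $T_j$ of minimal value. Hence $V\to X$ extends to $g:Z'\to X$.

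By Proposition~\ref{prop:exist}, the tensor point $\Gh\mapsto F_V(\Gh|_V)$ of $P$ has a centre $(x',\xi')$. This tensor point does not live on $P\setminus Z'$, so $x'\in Z'(L)$ by Lemma~\ref{lem:support}~(3). Then $x=g(x')$ and $\xi_\Fh=\xi'_{i_*g^*\Fh}$ form a centre of $F$.

Now let $(x,\xi)$ and $(\tilde x,\tilde\xi)$ be two centres. Let $j:U\to X$ be an affine open subset containing both points. By Lemma~\ref{lem:support} the functor lives on $U$, and evaluation on sheaves of the form $j_!\Gh$ turns both pairs into centres of $F_U$. Suppose that $h(x)\neq h(\tilde x)$ for some $h\in\Oh(U)$. Choose $y\in k$ transcendental over $\Q(h(x),h(\tilde x))$ and shrink $U$ so that $h-y$ is a unit. Applying $\xi$ and $\tilde\xi$ to the extension with class $\kappa(h-y)$ gives
\[ \kappa(h(x)-y)=F\kappa(h-y)=\kappa(h(\tilde x)-y).\]
By Lemma~\ref{lem:kummer} the quotient $(h(x)-y)/(h(\tilde x)-y)$ is algebraic. This contradicts the choice of $y$. Hence $x=\tilde x$.

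Finally, choose a locally closed immersion $\iota:U\to P$ into a product of lines. By Proposition~\ref{prop:rigid} for $F_U\circ\iota^*$, the transformations $\xi$ and $\tilde\xi$ agree on all sheaves $j_!\iota^*\Gh$. These include $j_!j^*\Fh$ for every $\Fh\in\Mh(X)$. As $x^*$ inverts $j_!j^*\Fh\to\Fh$, we get $\xi=\tilde\xi$.
\end{proof}

\section{Morphisms of varieties}\label{sec:morphisms}

\subsection*{Limit motives}
We recall limit motives in the form that we need. The construction goes back to Beilinson \cite{Be} and to Deligne's tangential base points \cite[\S15]{De}. For Voevodsky's motives it is due to Ayoub \cite{Ay}.

Let $0\to\Q\to\mathcal K\to\Q(-1)\to0$ be the Kummer extension on $\mathbb G_m$ and consider the ind-algebra
\[ \Ah_1=\varinjlim_n\,[n]_*\Q\ \tensor\ \varinjlim_n\mathrm{Sym}^n\mathcal K.\]
Its spectrum is a torsor under the group scheme $\hat\Z(1)\times\Q(1)$ in $\NM_k$.

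Let $S$ be a smooth variety, $s\in S$ a scheme theoretic point, and $t_1,\dots,t_r$ part of a regular system of parameters at $s$. After shrinking $S$ these are functions on $S$. Let $j:U\to S$ be the locus where they are invertible. Put $\Ah=\bigotimes_i t_i^*\Ah_1$ and $I=(\hat\Z(1)\times\Q(1))^r$. For $\Vh$ lisse on $U$ define
\begin{equation}\label{eq:limit}
 \Psi_s(\Vh)=s^*j_*(\Vh\tensor\Ah).
\end{equation}
The group $I$ acts on it through $\Ah$. By continuity $\Vh$ is defined over a finitely generated field, so its local monodromy is quasi-unipotent by Grothendieck's theorem. Hence the realisation of $\Psi_s(\Vh)$ is the nearby fibre of $\Vh$. It follows that $\Psi_s$ is an exact tensor functor over $k$ with values in $\NM_{k(s)}$. If $\Fh\in\Mh(S)$ is lisse on $U$, the unit of $\Ah$ gives a morphism $s^*\Fh\to\Psi_s(j^*\Fh)$. It is compatible with tensor products and realises to the specialisation map. If $s$ is the generic point of a divisor, then $\Psi_s$ is defined on all of $\NM_{k(S)}$.

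\begin{defn}
Let $Z$ be an irreducible variety with generic point $\eta$, and let $z\in Z(k)$. Choose a resolution of $Z$, a closed point above $z$ and regular parameters $t_1,\dots,t_d$ at this point. Compose the functors \eqref{eq:limit} for the generic points of $\{t_1=0\}$, $\{t_1=t_2=0\}$, and so on. We call the resulting functor $\Psi:\NM_{k(Z)}\to\NM_k$ a \emph{limit at $z$}. It comes with a morphism $\spe:z^*\to\Psi\eta^*$ of tensor points of $Z$.
\end{defn}

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item The morphism $\spe$ is invertible on sheaves which are lisse near $z$.
\item Let $j:U\to Z$ be a smooth dense open subset and $\Vh$ lisse on $U$. The morphisms $\spe:(j_*\Vh)_z\to\Psi(\Vh_\eta)$, for all limits at $z$, are jointly injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Both claims can be checked on the $\ell$-adic realisation. There $\spe$ is the specialisation map along one branch of $Z$ at $z$. Every branch occurs, because a resolution surjects onto the normalisation.
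\end{proof}

\subsection*{Tannaka duality}

\begin{thm}\label{thm:morphism}
Let $X$ be a projective variety, $Y$ a normal variety and $\Phi:\Mh(X)\to\Mh(Y)$ a tensor functor over $k$. There is a unique pair consisting of a morphism of varieties $f:Y\to X$ and a morphism $\xi:f^*\to\Phi$ of tensor functors over $k$.
\end{thm}
\begin{proof}
We may assume that $Y$ is irreducible. For each scheme theoretic point $\eta\in Y$ let $(c(\eta),\xi_\eta)$ be the centre of $\eta^*\Phi$, so that $c(\eta)\in X(k(\eta))$. Any pair $(f,\xi)$ induces these centres at all closed points. This shows uniqueness.

Let $Z$ be the closure of $\eta$ and $\Gamma_Z\subset Z\times X$ the closure of the graph of $c(\eta)$. Let $(z,x)$ be a closed point of $\Gamma_Z$ and $\Psi$ a limit at this point. As $\Gamma_Z\to Z$ is projective and birational, $\Psi$ is also a limit at $z$. We have morphisms of tensor points of $X$
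\begin{equation}\label{eq:two}
 c(z)^*\xrightarrow{\xi_z}z^*\Phi\xrightarrow{\spe}\Psi\eta^*\Phi\xleftarrow{\Psi\xi_\eta}\Psi c(\eta)^*\xleftarrow{\spe}x^*.
\end{equation}
By the uniqueness in Theorem~\ref{thm:centre}, we have $x=c(z)$ and the two compositions agree.

For $Z=Y$ this shows that the projective birational map $\Gamma_Y\to Y$ is bijective. By Zariski's Main Theorem, $\Gamma_Y$ is the graph of a morphism $f$, and $f(z)=c(z)$ at closed points. For general $Z$ it follows that $\Gamma_Z$ is the graph of $f|_Z$. Hence $c(\eta)=f(\eta)$ for all $\eta$, and \eqref{eq:two} says that $\xi_z$ and $\xi_\eta$ are compatible with every limit at every $z\in Z(k)$.

Fix $\Fh\in\Mh(X)$. We show by noetherian induction on a closed subset $W\subset Y$ that there is a morphism $f^*\Fh|_W\to\Phi(\Fh)|_W$ with stalk $\xi_z$ at each closed point $z$. Let $\eta$ be a generic point of $W$. Choose a smooth irreducible open neighbourhood $j:U\to W$ of $\eta$ on which both sheaves are lisse and $\xi_\eta$ extends to a morphism. By \eqref{eq:two} and Lemma~\ref{lem:limit}~(1), this extension has the right stalks. On the complement $i:W'\to W$ we have a morphism by induction. Every sheaf $\Gh$ on $W$ is the fibre product of $j_*j^*\Gh$ and $i_*i^*\Gh$ over $i_*i^*j_*j^*\Gh$. So the two morphisms glue if the two induced maps
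\[ i^*f^*\Fh\to i^*j_*j^*\Phi(\Fh)\]
agree. At closed points outside the closure of $U$ the target vanishes. At the others the maps agree by \eqref{eq:two} and Lemma~\ref{lem:limit}~(2).

For $W=Y$ we obtain $\xi_\Fh$. It is natural, compatible with tensor products and the identity on constant sheaves, because this is true on the stalks.
\end{proof}

\begin{cor}
In the situation of Theorem~\ref{thm:morphism}, the functor $\Phi$ agrees with $f^*$ on lisse sheaves. If $X$ and $Y$ are both normal and projective and $\Phi$ is an equivalence, then $f$ and $\xi$ are isomorphisms.
\end{cor}
\begin{proof}
A tensor transformation is invertible on dualisable objects. If $\Phi$ is an equivalence, let $(g,\xi')$ be attached to its inverse $\Phi'$. By uniqueness $g=f^{-1}$, and both $g^*f^*\to\Phi'f^*\to\Phi'\Phi$ and $f^*g^*\to\Phi g^*\to\Phi\Phi'$ are isomorphisms. The first shows that $\xi$ is surjective, the second that it is injective.
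\end{proof}

\section{Sections of motivic Galois groups}\label{sec:sections}

Let $K$ be a finitely generated extension of $k$. Base change $\NM_k\to\NM_K$ is dual to a homomorphism of motivic Galois groups $G(K)\to G(k)$. A group theoretic section of it gives a tensor functor $s:\NM_K\to\NM_k$ over $k$. Conversely, such a functor gives a group theoretic section, if we use the fibre functors $\omega$ on $\NM_k$ and $\omega\circ s$ on $\NM_K$. We therefore call such a functor $s$ a \emph{section}. Restriction to the generic point turns it into a tensor point of every model of $K$.

\begin{thm}\label{thm:section}
Let $s$ be a section.
\begin{enumerate}
\item There is a unique valuation ring $k\subset\Oh_v\subset K$ whose centre on every projective model of $K$ is the centre of $s$. Its residue field is $k$.
\item Let $X$ be a smooth projective model, $U\subset X$ the complement of a strict normal crossings divisor and $x\in X(k)$ the centre of $v$. Form $\Ah$, $I$ and $\Psi_x$ as in \eqref{eq:limit}, using local equations of the branches through $x$. Then $\Spec s(\Ah)$ is an $I$-torsor in $\NM_k$, and on lisse sheaves on $U$ the section is the twist of $\Psi_x$ by this torsor:
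\[ s(\Vh)\cong\big(\Psi_x(\Vh)\tensor s(\Ah)\big)^I.\]
In particular $s(\Vh)\cong\Vh_x$ if $x\in U$.
\end{enumerate}
\end{thm}
\begin{proof}
By uniqueness, the centres of $s$ are compatible with morphisms between projective models. By Zariski's description of the space of valuations as the limit of these models, the union of their local rings is a valuation ring. All centres are $k$-rational, so its residue field is $k$.

In (2), the exact tensor functor $s$ maps the torsor $\Spec\Ah$ to a torsor. Let $(x,\xi)$ be the centre on $X$. We evaluate $\xi$ on the ind-sheaf $j_*(\Vh\tensor\Ah)$, where $j$ is the inclusion into $X$ of the open set on which $\Ah$ is defined. This gives
\[ \Psi_x(\Vh)\to s(\Vh)\tensor s(\Ah).\]
As $\xi$ is a tensor transformation, this morphism is $I$-equivariant and compatible with tensor products in $\Vh$. Its linear extension
\[ \Psi_x(\Vh)\tensor s(\Ah)\to s(\Vh)\tensor s(\Ah)\]
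is a transformation of tensor functors from a rigid category to $s(\Ah)$-modules, hence an isomorphism. We take invariants and use $s(\Ah)^I=\unit$.
\end{proof}

\begin{rem}
Let $G(U)$ be the Tannaka dual of the lisse sheaves on $U$. The functor $\Psi_x$ with its $I$-action defines a homomorphism $I\rtimes G(k)\to G(U)$, whose image is the decomposition group at $x$. Part (2) says that $s$ takes values in this group, up to conjugation over $\Qb$. This is the shape of Grothendieck's birational section conjecture, compare \cite{Ko} and \cite{Br}.
\end{rem}

\begin{cor}\label{cor:curves}
Let $X$ be a smooth connected projective variety with function field $K$.
\begin{enumerate}
\item A tensor functor over $k$ from the lisse sheaves on $X$ to $\NM_k$ is the fibre at a point of $X(k)$ if and only if it extends to $\NM_K$.
\item Let $X$ be a curve and fix a uniformiser at each point. Then the isomorphism classes of sections correspond bijectively to the pairs of a point $x\in X(k)$ and an isomorphism class of $\hat\Z(1)\times\Q(1)$-torsors in $\NM_k$.
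\end{enumerate}
\end{cor}
\begin{proof}
In (1), a limit at $x$ extends the fibre at $x$. The converse is Theorem~\ref{thm:section} with $U=X$. In (2), the isomorphisms of Theorem~\ref{thm:section} are compatible with shrinking $U\subset X\setminus\{x\}$. So $s$ is determined by $x$ and $s(\Ah)$. Conversely, the twist of $\Psi_x$ by a torsor is a section. It has centre $x$, because $\spe$ takes values in the $I$-invariants. Its value on $\Ah$ is the algebra of the given torsor, because $\Psi_x(\Ah)=\Oh(I)$.
\end{proof}

There is also a version for homomorphisms of motivic Galois groups.

\begin{cor}
Let $L$ be any extension of $k$ and $F:\NM_K\to\NM_L$ a tensor functor over $k$. Assume that $F\kappa(h)\neq0$ for all $h\in K\setminus k$. Then $F$ is isomorphic to the base change along a unique $k$-embedding $K\to L$.
\end{cor}
\begin{proof}
Let $(x,\xi)$ be the centre on a projective model. If $x$ does not lie over the generic point, there is a non-constant $h$ which is regular at $x$ with $h(x)=1$. Then $F\kappa(h)=\kappa(1)=0$, contrary to the assumption. So $x$ is an embedding $K\to L$, and $\xi$ is an isomorphism because $\NM_K$ is rigid. Uniqueness is part of Theorem~\ref{thm:centre}.
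\end{proof}

\begin{rem}\label{rem:sharp}
Suppose that $k$ is an algebraically closed field such that $\Ext^2$ vanishes in $\NM_k$. Beilinson's conjectures predict this for $k=\Qb$. Let $K=k(t)$ and write $G(K)=\Pi\rtimes G(k)$ by means of the limit at $\infty$. The Kummer extensions of the functions $t-a$ define a surjection $\Pi\to A=\prod_{a\in k}\Q(1)$, and the unipotent radical $\Pi_u$ still surjects onto $A$. By the vanishing of $\Ext^2$, every section of $A\rtimes G(k)\to G(k)$ lifts to $\Pi_u\rtimes G(k)$. Hence the classes $s\kappa(t-a)$ can be prescribed at will. Take $\kappa(2)$ for $a=0$ and $0$ for all other $a$. A centre $\tau\neq\infty$ would give $\kappa(\tau-a)=0$ for almost all $a$, and the centre $\infty$ would give $s\kappa(t/(t-1))=0$. So this section has no centre.

The same argument applies unconditionally to variations of mixed Hodge structure, since $\Ext^2$ vanishes for mixed Hodge structures. Over $\C$, our results thus describe a rigidity of motives which is lost in their Hodge realisation.
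\end{rem}

\end{document}
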